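\documentclass[11pt]{amsart}

\usepackage{geometry}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\theoremstyle{remark}
\newtheorem{example}{Example}
\newtheorem*{remark}{Remark}

\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_q}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}_\psi}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\pH}{{}^{p}\!H}

\title[Irreducible polynomials with coefficients in a small set]{Irreducible polynomials over a finite field with coefficients in a set of square-root size}
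\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the monic irreducible polynomials of degree $n$ over $\F_q$ whose coefficients lie in an arbitrary set of at least $C\sqrt q$ elements, where $C$ is an absolute constant. The asymptotic formula has a power saving and is uniform in $q$, in every characteristic. Thus $q-C\sqrt q$ values may be forbidden, where Porritt's theorem allows $\sqrt q/2$. Apart from the value of $C$, this range is best possible.
\end{abstract}

\maketitle

\section{Introduction}

A long line of work asks for irreducible polynomials over a finite field whose coefficients obey given conditions. The condition studied here is that certain values are forbidden. For a set $\cR\subset\F_q$ of size $s$, let $N(\cR,n)$ be the number of monic irreducible polynomials of degree $n$ with no non-leading coefficient in $\cR$. Following Maynard's work on primes with missing digits~\cite{May}, Porritt~\cite{Por} found an asymptotic formula for $N(\cR,n)$ when $s<\sqrt q/2$, $q\geq500$ and $n\geq100(\log q)^2$. We show that it is enough for about $\sqrt q$ values to be \emph{allowed}.

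\begin{theorem}\label{thm}
There is an absolute constant $C$ with the following property. Let $\cR\subset\F_q$ have size $s\leq q-C\sqrt q$, put $\eta=\sqrt q/(q-s)$, and let $n\geq120$. Then
\[N(\cR,n)=\frac{(q-s)^n}{n}\left(\fS+O\big(\eta^{n/600}\big)\right)\]
with an absolute implied constant. Here $\fS$ is the singular series \eqref{sing}, and $|\fS-1|\leq7\eta^2$.
\end{theorem}

\begin{remark}
The theorem is false with $C=1$. Indeed, if $q$ is a square and the allowed set is the subfield of size $\sqrt q$, then $N(\cR,n)=0$ for all even $n$. Our value of $C$ is effective but very large, and the theorem is empty for $q<C^2$, so it does not replace~\cite{Por} for $q$ of moderate size. For prime $q$ one expects much smaller allowed sets to suffice, and we do not prove this.
\end{remark}

Under a mild additive condition the singular series reduces to the constant found in~\cite{Por}. Fix a nontrivial additive character $\psi$ of $\F_q$.

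\begin{theorem}\label{thm2}
In the setting of Theorem~\ref{thm}, suppose that $0<\rho<1$ and that $|\sum_{a\notin\cR}\psi(ar)|\leq\rho(q-s)$ for all $r\in\F_q^\times$. Then
\[N(\cR,n)=\frac{q}{q-1}\frac{(q-s)^n}{n}\left(\kappa+O\Big(e^{-\sqrt{2n\log(1/\eta)\log(1/\rho)}}+\eta^{n/600}\Big)\right),\]
where $\kappa=1$ if $0\in\cR$ and $\kappa=1-1/(q-s)$ otherwise.
\end{theorem}

Such a $\rho$ exists exactly when $\F_q\setminus\cR$ lies in no coset of a proper additive subgroup. This is automatic when $q$ is prime, and also when $s<q/2$.

\begin{example}
Let $p$ be prime and allow any $C\sqrt p$ or more elements of $\F_p$. Then $N(\cR,n)\sim\frac{p\kappa}{p-1}(p-s)^n/n$ as $n\to\infty$. Theorem~2 of~\cite{Por} gives this when the allowed elements are consecutive and number more than $p^{3/4+\delta}$.
\end{example}

\begin{example}
If $s\leq\sqrt q/2$ and $q$ is large, we may take $\rho=q^{-1/2}$, and $\eta\leq q^{-1/3}$. The error in Theorem~\ref{thm2} is then $O(q^{-\sqrt{n/3}}+q^{-n/1800})$, to be compared with $O(q^{-\sqrt n/7})$ in~\cite{Por}.
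\end{example}

Moses~\cite{Mos} treated small forbidden sets that vary with the position. Ar\'evalo and Lal\'in~\cite{AL} carried Porritt's argument over to expansions in an arbitrary polynomial base, and they discuss forbidding a fixed proportion of the digits (a fifth in general, and a third in a structured example). We know of no earlier result for fixed $q$ in which an arbitrary allowed set may have small density. For fixed $n$ and $q\to\infty$, squares and multiplicative subgroups were treated by Bary-Soroker and Shmueli~\cite{BSS} and by Ostafe and Shparlinski~\cite{OS}. For the squarefree analogue see Bazlov~\cite{Baz}.

We use the circle method only for the main term. For the rest we apply H\"older's inequality and complete a block of middle coefficients, as in Karatsuba's bound for double character sums~\cite{Kar}. The completed sum must then be averaged over a very sparse product set. Lemma~\ref{transfer} shows that, for a family of cubic exponential sums, such an average is controlled by the mean square over all parameters \emph{in large extensions of $\F_q$}. The loss is only exponential in the number of variables. The mean square is then estimated geometrically, with constants that are free to depend on $n$.

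Several ingredients have precedents. Moments were used to stratify exponential sums by Katz~\cite{Kat2} and by Xu~\cite{Xu}, who also counts the points of the strata in boxes. Measuring a sheaf by Betti numbers is the theme of~\cite{SFFK}. Low-degree parametrisations are used to bound Betti numbers by Gou, Wang and Xu~\cite{GWX}, who credit Sawin and Shusterman for the idea. Our sheaves for factorisation functions follow Sawin~\cite{Saw}, and bounding a sum by the dimension of a bad locus goes back to Hooley and Katz~\cite{Hoo}. Lemma~\ref{sieve} is a variant of arguments in~\cite{Por} and~\cite{BKK}.

\section{Definitions and set up}

Throughout, $n\geq120$ and $Q$ denotes a power of $q$. We extend $\psi$ to $\F_Q$ by composing with the trace. Constants implied by $O$ and $\ll$ are absolute. Those implied by $\lesssim$ may depend on $n$ and $q$, but not on $Q$ or on any variable defined over $\F_Q$. We write $\E_{x\in X}$ for the uniform average over a finite set $X$.

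The following notation is used over $\F_Q$, the case $Q=q$ included. Let $\cM_n$ be the set of monic polynomials of degree $n$, let $f_j$ be the coefficient of $t^j$ in $f$, and put $|f|=Q^{\deg f}$. Divisors and moduli are monic, $\varpi$ denotes a monic irreducible, and $\mu,\phi,\Lambda$ are the M\"obius, Euler and von Mangoldt functions. For $\theta=\sum_{j\geq0}\theta_jt^{-j-1}$, put $\mathbf e(\theta f)=\psi(\sum_j\theta_jf_j)$. We call the $\theta_j$ the digits of $\theta$. The Ramanujan sum
\[c_g(f)=\sum_{\substack{\deg a<\deg g\\(a,g)=1}}\mathbf e(af/g)=\sum_{b\mid(g,f)}\mu(g/b)|b|\]
is multiplicative in $g$, and $\sum_{g\mid b}c_g(f)=|b|\mathbf 1_{b\mid f}$. We also need the identity
\begin{equation}\label{mg}
\sum_{\substack{b\in\cM_i\\ g\mid b}}\mu(b)=\mu(g)m_g(i-\deg g),\quad\text{where}\quad\sum_jm_g(j)u^j=(1-Qu)\prod_{\varpi\mid g}(1-u^{\deg\varpi})^{-1}.
\end{equation}

We work with slightly more general coefficients than the theorems require. Let $\nu_0,\ldots,\nu_{n-1}$ be probability measures on $\F_q$ with all atoms at most $\beta$, and put $\eta=\beta\sqrt q$. Note that $q\beta\geq1$. Write $\E_\nu$ for the expectation over $f\in\cM_n(\F_q)$ with independent coefficients $f_j$ of law $\nu_j$, and put $\widehat\nu_j(r)=\sum_a\nu_j(a)\psi(ar)$. In the theorems, each $\nu_j$ is uniform on $\F_q\setminus\cR$ and $\beta=1/(q-s)$. With $n_0=\lfloor n/5\rfloor$, define
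\begin{equation}\label{sing}
E(g)=\E_\nu\,c_g(f),\qquad\fS=\sum_{\deg g\leq n_0}\frac{\mu(g)}{\phi(g)}E(g).
\end{equation}
For $f\in\cM_n$ we have
\begin{equation}\label{Ki}
\Lambda(f)=-\sum_{i=0}^n iK_i(f),\qquad\text{where}\quad K_i(f)=\sum_{\substack{b\mid f\\ \deg b=i}}\mu(b).
\end{equation}
The terms with $i\leq n_0$ will produce $\fS$, and the others will be small.

Let $V_m$ be the space of polynomials of degree at most $m$, viewed as binary forms of degree $m$. Thus a polynomial of degree $m-e$ has a root of multiplicity $e$ at $\infty$. For a nonzero form $f$, let $\omega(f)$ be its number of distinct roots in $\PP^1(\Fb)$. We extend $K_i$ to nonzero forms over $\F_Q$ by $\sum_iK_i(f)u^i=\prod_v(1-u^{\deg v})$, the product being over the closed points of $\PP^1$ at which $f$ vanishes, and we set $K_i(0)=0$. For any function $F$ on $V_n$,
\begin{equation}\label{monic}
\E_{f\in\cM_n}F(f)=\sum_{\lambda\in\F_Q}\psi(-\lambda)\,\E_{f\in V_n}F(f)\psi(\lambda f_n).
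\end{equation}

Fix a prime $\ell\nmid q$ and identify $\Ql$ with $\mathbb C$. Let $\cL(\Phi)$ be the Artin--Schreier sheaf of a function $\Phi$. We use the trace formula, Deligne's theory of weights~\cite{Del} and the basic theory of perverse sheaves~\cite{BBD}, together with the following four results.

\begin{itemize}
\item[(A)] For a variety $Y$, the Fourier--Deligne transform on $Y\times\A^m$ is an equivalence and is exact for the perverse $t$-structure. It commutes with pullback in $Y$, and with $R\jmath_*$ for an open immersion $\jmath$ into $Y$. See \cite[\S2.1]{KL} and \cite[\S\S1.2--1.3]{Lau}.
\item[(B)] There is an absolute $C_0\geq1$ such that $\sum_j\dim H^j_c(\A^M_{\Fb},\cL(\Phi))\leq C_0^M$ for every polynomial $\Phi$ of degree at most $3$ in $M\geq1$ variables over $\Fb$. This is a special case of \cite[Theorem 12]{Kat1}.
\item[(C)] If $\chi$ is a nonprincipal Dirichlet character modulo $G\in\F_Q[t]$, then $L(u,\chi)$ is a polynomial of degree less than $\deg G$ whose inverse roots have modulus at most $\sqrt Q$. This is Weil's theorem; see~\cite{Ros}.
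\item[(D)] Let $h\neq0$ have degree less than $n$. The proportion of $f\in\cM_n(\F_Q)$ for which $f$ and $f+h$ have given factorisation types is the product of the probabilities of these cycle types in $S_n$, up to an error $\lesssim Q^{-1/2}$. This is \cite[Theorem 1.4]{ABR}, valid in every characteristic since $n>2$.
\end{itemize}

\section{Lemmas}

We begin with an inequality of Schwartz--Zippel type for perverse sheaves. For $J\subset\{1,\ldots,N\}$, let $T_J$ be the Fourier transform on $\A^N$ in the coordinates $J$. For a perverse sheaf $P$ on $\A^N_{\Fb}$, let $r_J(P)$ be the generic rank of $\cH^{-N}(T_JP)$. By (A), $r_J$ is additive in short exact sequences. In the first two lemmas, $\nu$ is any product of $N$ probability measures on $\F_q$ with atoms at most $\beta$.

\begin{lemma}\label{SZ}
For every perverse sheaf $P$ on $\A^N_{\Fb}$ and every integer $c\geq0$,
\[\E_{x\sim\nu}\dim\cH^{c-N}(P)_x\leq\beta^c\sum_{|J|=c}r_J(P).\]
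\end{lemma}

\begin{proof}
We use induction on $N$, the case $N=0$ being trivial. Write $h_c(P,x)$ for the dimension on the left; it vanishes for $c<0$. For $a\in\F_q$, let $\iota_a$ be the inclusion of the hyperplane $x_N=a$. The complex $\iota_a^*P$ has perverse cohomology only in degrees $-1$ and $0$ \cite[4.1.10]{BBD}. Call these perverse sheaves $P'_a$ and $P''_a$. The triangle $P_a'[1]\to\iota_a^*P\to P_a''$ gives
\begin{equation}\label{tri}
h_c(P,(x,a))\leq h_c(P_a',x)+h_{c-1}(P_a'',x).
\end{equation}
We claim that, for $J\subset\{1,\ldots,N-1\}$,
\begin{equation}\label{ranks}
r_J(P_a')\leq r_J(P),\qquad\sum_{a\in\F_q}r_J(P_a'')\leq r_{J\cup\{N\}}(P).
\end{equation}

By (A) we have $T_JP_a'=\pH^{-1}(\iota_a^*T_JP)$. So $r_J(P_a')$ is the rank of $\cH^{-N}(T_JP)$ at the generic point of the hyperplane. As $T_JP$ is perverse, this sheaf has no local sections supported on a proper closed subset. It therefore embeds in the direct image of its restriction to a dense open set on which it is lisse. Since $\A^N$ is normal, the stalks of that direct image have dimension at most the generic rank. This proves the first inequality.

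Next, $\iota_{a*}P_a''$ is the largest quotient of $P$ supported on $x_N=a$. These hyperplanes are disjoint, so $\bigoplus_a\iota_{a*}P_a''$ is a quotient of $P$. Moreover $T_{J\cup\{N\}}(\iota_{a*}P_a'')$ is the external product of $T_JP_a''$ with a shifted lisse sheaf of rank one. The second inequality follows by additivity.

Now average \eqref{tri}. By the inductive hypothesis and \eqref{ranks}, the first term contributes at most $\beta^c\sum r_J(P)$, summed over the $J$ of size $c$ that omit $N$. In the second term we bound the probability of each $a$ by $\beta$, and we get the same sum over the $J$ of size $c$ that contain $N$.
\end{proof}

The next lemma is the link between large extension fields and $\F_q$. The constant $B$ in its hypothesis does not appear in its conclusion.

\begin{lemma}\label{transfer}
Let $\Phi\in\F_q[x_1,\ldots,x_N,z_1,\ldots,z_M]$ have degree at most $3$, where $M\geq1$, and put $S_Q(x)=\sum_{z\in\F_Q^M}\psi(\Phi(x,z))$. Suppose there are real numbers $B$ and $w$ such that
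\[\E_{x\in\F_Q^N}|S_Q(x)|^2\leq BQ^w\quad\text{for all }Q.\]
If $\beta\leq q^{-1/2}$, then $\E_{x\sim\nu}|S_q(x)|\leq(2C_0)^{N+M}q^{w/2}$.
\end{lemma}

\begin{proof}
In this proof, constants implied by $\lesssim$ may depend on $\Phi$. Let $\mathcal K$ be the direct image with compact supports of $\cL(\Phi)$ on $\A^N_{\F_q}$. It is a mixed complex with trace function $S_Q$. In the Grothendieck group, write $[\mathcal K]=\sum_Pn_P[P]$, where the $P$ are distinct simple perverse sheaves over $\F_q$ and the $n_P$ are nonzero integers. Each $P$ is pure of some integer weight $w_P$ \cite[5.3.4]{BBD}. If $t_P$ is its trace function, then $S_Q=\sum n_Pt_P$. We may assume that this sum is not empty.

By (A), the sum $\sum_mr_J(\pH^m\mathcal K)$ is the total dimension of the stalk of $T_J\mathcal K$ at a general point. Up to a shift, this stalk is the compactly supported cohomology of $\A^{M+|J|}$ with coefficients in the Artin--Schreier sheaf of a polynomial of degree at most $3$. Hence (B) gives
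\begin{equation}\label{cx}
\sum_P|n_P|\,r_J(P)\leq C_0^{N+M}\quad\text{for every }J.
\end{equation}

We next show that $w^*=\max_Pw_P$ is at most $N+w$, by the orthogonality argument of~\cite{Kat2}. Let $Y$ be the support of some $P$ of weight $w^*$, and put $d=\dim Y$. Let $\Sigma$ be the set of the $P$ with weight $w^*$ and support $Y$. Take a sufficiently small smooth dense open set $U\subset Y$. On $U$, each $P\in\Sigma$ is $\mathcal V_P[d]$, where the $\mathcal V_P$ are distinct irreducible lisse sheaves, pure of weight $w^*-d$. Any other $P$ either vanishes on $U$, or has support $Y$ and smaller weight, or has larger support. In the last case its cohomology on $U$ lies in degrees less than $-d$. In all three cases $t_P\lesssim Q^{(w^*-d-1)/2}$ on $U(\F_Q)$. By the trace formula and Deligne's theorem, up to an error $\lesssim Q^{-1/2}$ we therefore have
\[Q^{-w^*}\sum_{x\in U(\F_Q)}|S_Q(x)|^2=\sum_{P,P'\in\Sigma}n_Pn_{P'}\operatorname{tr}\Big(\mathrm{Frob}_Q\,\Big|\,H_c^{2d}(U_{\Fb},\mathcal V_P\otimes\mathcal V_{P'}^\vee)(d)\Big).\]
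The sheaf $\mathcal V_P\otimes\mathcal V_{P'}^\vee$ is semisimple of weight $0$, so $\mathrm{Frob}_q$ acts semisimply on this space, with eigenvalues of modulus $1$. By Poincar\'e duality and Schur's lemma, the eigenvalue $1$ occurs once if $P=P'$ and does not occur otherwise. The Ces\`aro mean of the right side over $Q=q,q^2,\ldots$ is thus $\sum_{P\in\Sigma}n_P^2\geq1$. The left side is at most $BQ^{N+w-w^*}$, so $w^*\leq N+w$.

It follows that $\cH^{c-N}(P)$ has weights at most $w+c$. By Lemma~\ref{SZ},
\[\E_{x\sim\nu}|t_P(x)|\leq\sum_{c=0}^Nq^{(w+c)/2}\beta^c\sum_{|J|=c}r_J(P)\leq q^{w/2}\sum_Jr_J(P).\]
Multiply by $|n_P|$, sum over $P$, and apply \eqref{cx} to each of the $2^N$ sets $J$.
\end{proof}

The functions $K_i$ are of the shape required in Lemma~\ref{transfer}.

\begin{lemma}\label{cubic}
For $1\leq i\leq n$ there is a polynomial $\Phi(f,z)$ over $\F_q$ of degree at most $3$, in the coefficients of $f$ and at most $7n$ further variables $z$, such that
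\[K_i(f)=Q^{-n-2i}\sum_z\psi(\Phi(f,z))\quad\text{for all }Q\text{ and all }f\in\cM_n(\F_Q).\]
\end{lemma}

\begin{proof}
For $b\in\cM_i$ we have $\mu(b)=c_b(1)=\sum_a\psi(a_{i-1})$, summed over the $a$ coprime to $b$ with $\deg a<i$. For each such $a$ the equation $au+bv=1$ has exactly one solution with $\deg u,\deg v<i$, and for other $a$ it has none. So we may take
\[\Phi=a_{i-1}+\sum_{0\leq j<n}\lambda_j(be-f)_j+\sum_{0\leq j<2i}\lambda'_j(au+bv-1)_j.\]
The variables are the coefficients of $b\in\cM_i$, $e\in\cM_{n-i}$ and $a,u,v\in V_{i-1}$, together with the $\lambda_j$ and $\lambda_j'$. There are $2n+5i$ of them.
\end{proof}

We now turn to the estimates over $\F_Q$, which will verify the hypothesis of Lemma~\ref{transfer}. Let $\epsilon$ be a regular function on a variety $Y$ over $\Fb$, and let $\jmath$ be the inclusion of $\{\epsilon\neq0\}$. A sheaf $\cG$ on this open set is \emph{clean} at a point $y$ with $\epsilon(y)=0$ if $(R\jmath_*\cG)_y=0$. This can be tested after pullback along a smooth map. It passes to direct sums and summands, and to tensor products with sheaves that are lisse near $y$ in $Y$. It also passes to direct images under finite maps, if it holds at all points above $y$.

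\begin{lemma}\label{clean}
\textup{(i)} Let $Y=Y_0\times\A^1$, with last coordinate $\sigma$. If $\epsilon$ and the sheaf $\mathcal N$ are pulled back from $Y_0$, then $\mathcal N\otimes\cL(\sigma/\epsilon)$ is clean along $\epsilon=0$.

\textup{(ii)} Let $\cG$ be a constructible sheaf of weights at most $0$ on $V_n$ over $\F_Q$. Let $Z\subset\PP(V_n)$ be closed, of dimension at most $z\geq-1$. Suppose that the pullback of $\cG$ under $(f,\epsilon)\mapsto f/\epsilon$ is clean at $(f,0)$ whenever $f\neq0$ and $[f]\notin Z$. Then
\[\big|\E_{f\in V_n}\operatorname{tr}(\mathrm{Frob}_f\mid\cG)\big|\leq Q^{(z-n)/2}\sum_j\dim H_c^j(V_{n,\Fb},\cG).\]
\end{lemma}

\begin{proof}
(i) Let $\tau$ be the variable dual to $\sigma$. The Fourier transform of the sheaf is supported on $\{\tau\epsilon=-1\}$, which is closed in $Y_0\times\A^1$ and disjoint from $\{\epsilon=0\}$. Its direct image under $\jmath$ therefore vanishes along $\epsilon=0$. By (A), the same holds before the transform.

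(ii) Work over $\Fb$, and let $\jmath:V_n\to\PP^{n+1}$ be the projective closure. By hypothesis, the cone $\mathcal C$ of $\jmath_!\cG[n+1]\to R\jmath_*\cG[n+1]$ is supported on $Z$, viewed in the hyperplane at infinity. The complex $\cG[n+1]$ lies in perverse degrees at most $0$. Since $\jmath$ is affine, so does $R\jmath_*\cG[n+1]$ \cite[4.1.1]{BBD}, and hence so does its restriction $\mathcal C$. Thus $H^j(Z,\mathcal C)=0$ for $j>z$ \cite[4.2.4]{BBD}. Artin's theorem gives $H^j(V_n,\cG)=0$ for $j>n+1$. The long exact sequence now shows that $H^j_c(V_n,\cG)=0$ for $j>n+z+2$. Apply the trace formula and Deligne's theorem, and divide by $Q^{n+1}$.
\end{proof}

Consider the finite map $(\PP^1)^n\to\PP(V_n)$ which multiplies $n$ linear forms. Let $\cP_n$ be the direct image of $\Ql$, pulled back to $V_n\setminus0$ and extended by zero to $V_n$. It is lisse on the squarefree forms. Put
\[\mathcal F_i=\big(\cP_n\otimes{\textstyle\bigwedge^i}\,\Ql^{\,n}\big)^{S_n},\]
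a direct summand of a sum of copies of $\cP_n$. The space $\bigwedge^j\Ql^{\,e}$ has no $S_e$-invariants for $j\geq2$. Hence the stalk of $\mathcal F_i$ at $f\neq0$ is the $i$th exterior power of the permutation module on the distinct roots of $f$. So $\mathcal F_i$ has weight $0$ and trace function $(-1)^iK_i$. The sheaves to which we apply Lemma~\ref{clean}(ii) are built from $\mathcal F_i$ and vary in algebraic families that depend only on $n$ and $q$. By constructibility, their Betti numbers are $\lesssim1$.

\begin{lemma}\label{twist}
Let $h\in V_n(\F_Q)$, and let $\xi(f)=\lambda f_n+\sum_{n/3\leq j\leq2n/3}\xi_jf_j$ be a linear form over $\F_Q$ in which the $\xi_j$ are not all zero. Then
\[\E_{f\in V_n}K_i(f)K_i(f+h)\psi(\xi(f))\lesssim Q^{-n/24}.\]
\end{lemma}

\begin{proof}
We apply Lemma~\ref{clean}(ii) with $Z=\{[f]:\omega(f)\leq11n/12\}$, which has dimension at most $11n/12$. Let $f^*$ be a nonzero form outside $Z$. It suffices to show that
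\[\cG=\cP_n(f)\otimes\cP_n(f+\epsilon h)\otimes\cL(\xi(f)/\epsilon)\]
is clean at $(f^*,0)$.

Write $f^*=F^*U^*$, where $F^*\in V_r$ carries the multiple roots with their full multiplicities. Thus $U^*$ is squarefree and coprime to $F^*$. Since $\omega(f^*)\leq n-r/2$, we have $r<n/6$. Let $j_0$ be the largest $j\leq2n/3$ with $\xi_j\neq0$, and let $t^v$ be the lowest power of $t$ occurring in $(F^*)^2$. Then $v\leq2r<j_0<n-2r$, so $g=t^{j_0-v}$ lies in $V_{n-2r}$. The polynomial $(F^*)^2g$ has degree less than $n$, and the lowest power of $t$ in it is $t^{j_0}$. Hence $\xi((F^*)^2g)\neq0$.

Let $Y$ be the variety of all $(F,U,F',U',\epsilon)\in(V_r\times V_{n-r})^2\times\A^1$ with
\[F'U'=FU+\epsilon h,\qquad\xi(FF'g)\neq0.\]
It contains $y^*=(F^*,U^*,F^*,U^*,0)$. Multiplication $V_r\times V_{n-r}\to V_n$ is smooth at coprime pairs, because its differential is onto there. So the map $Y\to V_n\times\A^1$ given by $(FU,\epsilon)$ is smooth at $y^*$. On coprime pairs, $\cP_n(FU)$ is a sum of $\binom nr$ copies of $\cP_r(F)\otimes\cP_{n-r}(U)$. Near $y^*$, the pullback of $\cG$ is therefore the tensor product of a lisse sheaf with
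\begin{equation}\label{local}
\cP_r(F)\otimes\cP_r(F')\otimes\cL(\xi(FU)/\epsilon).
\end{equation}

The additive group acts on $Y$ by
\[(U,U')\mapsto(U+\alpha F'g,\;U'+\alpha Fg).\]
This fixes $F$, $F'$ and $\epsilon$, and adds $\alpha\,\xi(FF'g)$ to $\sigma=\xi(FU)$. Since $\xi(FF'g)$ is invertible on $Y$, we get $Y\cong Y_0\times\A^1$ with $Y_0=\{\sigma=0\}$ and last coordinate $\sigma$. By Lemma~\ref{clean}(i), the sheaf \eqref{local} is clean at $y^*$.
\end{proof}

To deal with the untwisted correlation we bound the fourth moment of
\[\widehat K_i(\xi)=\E_{f\in V_n}K_i(f)\psi(\xi(f)),\]
where $\xi$ runs over the linear forms on $V_n(\F_Q)$. Let $0\leq D\leq n$. We say that a nonzero $G\in V_D(\Fb)$ \emph{annihilates} $\xi$ if $\xi(GV_{n-D})=0$, and we call $n-D-\omega(G)$ the \emph{defect} of $G$. Let $\delta(\xi)$ be the largest defect of an annihilator of $\xi$, or $0$ if no annihilator has positive defect.

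\begin{lemma}\label{sup}
We have $|\widehat K_i(\xi)|^2\lesssim Q^{\delta(\xi)+1-n}$.
\end{lemma}

\begin{proof}
Let $Z$ be the closed set of the $[f]$, with $f=l_1\cdots l_n$ a product of linear forms, for which $\xi(V_1f/l_j)=0$ for all $j$. Let $z=\dim Z$, with $z=-1$ if $Z$ is empty.

On $V_n\setminus0$, the sheaf $\cP_n$ is the direct image of $\Ql$ from the finite cover $\widetilde V=(\PP^1)^n\times_{\PP(V_n)}(V_n\setminus0)$. This cover is smooth, being a $\mathbb G_m$-torsor over $(\PP^1)^n$. At any point above $f$, its tangent space maps onto $\sum_jV_1f/l_j$. So if $[f]\notin Z$, the map $(\epsilon,\xi):\widetilde V\times\A^1\to\A^2$ is smooth at every point above $(f,0)$. By Lemma~\ref{clean}(i), $\cL(\xi/\epsilon)$ is clean at these points, and hence $\cP_n\otimes\cL(\xi/\epsilon)$ is clean at $(f,0)$. Lemma~\ref{clean}(ii) gives $|\widehat K_i(\xi)|^2\lesssim Q^{z-n}$.

It remains to show that $z\leq\delta(\xi)+1$, and we may assume $z\geq1$. Choose multiplicities $e_1,\ldots,e_m$ such that the forms $f=l_1^{e_1}\cdots l_m^{e_m}$, with non-proportional $l_j$, meet $Z$ in dimension $z$. Put $G=\prod_jl_j^{e_j-1}\in V_{n-m}$. By Lagrange interpolation, $\sum_jV_1f/l_j=GV_m$. So $[f]\in Z$ exactly when $G$ annihilates $\xi$.

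The set of all $(l_1,\ldots,l_m)\in(\PP^1)^m$ for which $G$ annihilates $\xi$ is therefore closed and of dimension at least $z$. Being projective, it maps onto $(\PP^1)^z$ under some coordinate projection. Hence it contains a point at which $z$ of the $l_j$ coincide. The corresponding $G$ has $\omega(G)\leq m-z+1$, so its defect is at least $z-1$.
\end{proof}

\begin{lemma}\label{mean}
Let $n/2\leq i\leq n$ and $0\leq D\leq n$. For every nonzero $G\in V_D(\F_Q)$,
\[\sum_{\xi\text{ annihilated by }G}|\widehat K_i(\xi)|^2\lesssim Q^{D+2-n}.\]
\end{lemma}

\begin{proof}
We may assume $Q>n$. The function $K_i$ is invariant under $\mathrm{GL}_2(\F_Q)$, so we may assume that $G$ is a monic polynomial of degree exactly $D$. By Parseval's identity, the sum equals $Q^{D-2n-2}\|\Delta\|^2$. Here $\|\cdot\|$ is the $\ell^2$ norm on residues modulo $G$, and
\[\Delta(a)=\sum_{f\in V_n,\ f\equiv a\bmod G}K_i(f).\]
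So we must show that $\|\Delta\|\lesssim Q^{n/2+2}$.

Every nonzero $f\in V_n$ is uniquely $Ff'$, where $f'\in\cM_{n'}$ is coprime to $G$, and $F\in V_{n-n'}$ vanishes only at roots of $G$ and at $\infty$. There are $\lesssim Q$ choices of $(n',F)$. We have $K_i(f)=\sum_jK_{i-j}(F)K_j(f')$, and a nonzero term has $i-j\leq n-n'$, so that $n'-j\leq n/2$.

Fix $n'$, $F$ and such a $j$. The class of $Ff'$ modulo $G$ determines, and is determined by, the class of $f'$ modulo $G/(G,F)$. By orthogonality of the characters to the latter modulus, the corresponding part of $\Delta$ has norm
\[\lesssim\max_{\chi\bmod G}\Big|\sum_{f'\in\cM_{n'}}K_j(f')\chi(f')\Big|=\max_{\chi\bmod G}\Big|\sum_{b\in\cM_j}\mu(b)\chi(b)\Big|\,\Big|\sum_{e\in\cM_{n'-j}}\chi(e)\Big|.\]
The two sums on the right are coefficients of $1/L(u,\chi)$ and $L(u,\chi)$. For nonprincipal $\chi$, their product is $\lesssim Q^{n'/2}$ by (C). For principal $\chi$, the first is $m_G(j)\lesssim Q$ and the second is at most $Q^{n'-j}\leq Q^{n/2}$. Each part thus has norm $\lesssim Q^{n/2+1}$, and the triangle inequality finishes the proof.
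\end{proof}

\begin{corollary}\label{fourth}
For $n/2\leq i\leq n$ we have $\sum_\xi|\widehat K_i(\xi)|^4\lesssim Q^{3-n}$.
\end{corollary}

\begin{proof}
Parseval's identity gives $\sum_\xi|\widehat K_i(\xi)|^2\lesssim1$. So by Lemma~\ref{sup}, the $\xi$ with $\delta(\xi)=0$ contribute $\lesssim Q^{1-n}$. Now fix $1\leq\delta\leq n$, and split the $\xi$ with $\delta(\xi)=\delta$ into two classes.

In the first class, the annihilator of defect $\delta$ is unique up to scalars. By Galois invariance it may be taken over $\F_Q$. Up to scalars, there are $\lesssim Q^{n-D-\delta}$ forms over $\F_Q$ of degree $D$ and defect $\delta$. By Lemma~\ref{mean}, the sum of $|\widehat K_i(\xi)|^2$ over this class is $\lesssim Q^{2-\delta}$. By Lemma~\ref{sup}, the class contributes $\lesssim Q^{3-n}$.

In the second class, $\xi$ has two non-proportional annihilators $G\in V_D$ and $G'\in V_{D'}$ of defect $\delta$. Suppose that $GV_{n-D}\cap G'V_{n-D'}\neq0$. Then the least common multiple of $G$ and $G'$ has degree at most $n$, and a dimension count shows that $GV_{n-D}+G'V_{n-D'}$ consists of all multiples of $(G,G')$ in $V_n$. So $(G,G')$ annihilates $\xi$. It is a proper divisor of $G$ or of $G'$, and so has defect greater than $\delta$, which is impossible. The sum of the two spaces is therefore direct. Letting $G$ and $G'$ vary, we see that the second class lies in a fixed variety of dimension at most
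\[(n-D-\delta)+(n-D'-\delta)+(n+1)-(n-D+1)-(n-D'+1)=n-1-2\delta.\]
It has $\lesssim Q^{n-1-2\delta}$ members, and by Lemma~\ref{sup} it contributes $\lesssim Q^{1-n}$.
\end{proof}

Put $k=\lfloor n/30\rfloor$. Since $n\geq120$, we have
\begin{equation}\label{k}
k\geq n/40,\qquad2k+2\leq n/12.
\end{equation}
Fix a set $I$ of $k$ integers in $[n/3,2n/3]$. Let $W$ be the span of the $t^j$ with $j\in I$, and let $X$ be the set of $x\in\cM_n$ with $x_j=0$ for all $j\in I$. Each $f\in\cM_n$ is then uniquely $x+y$ with $x\in X$ and $y\in W$.

\begin{lemma}\label{shifts}
Let $n_0<i\leq n$ and $\Gamma(h)=\E_{f\in\cM_n}K_i(f)K_i(f+h)$. Then $\sum_{h\in W}\Gamma(h)^{14}\lesssim1$.
\end{lemma}

\begin{proof}
The term $h=0$ is $\lesssim1$. Suppose first that $i\leq n/2$. The least common multiple of two elements of $\cM_i$ has degree at most $n$. So the Chinese remainder theorem and \eqref{mg} give
\[\Gamma(h)=Q^{-2i}\sum_{b,b'\in\cM_i}\mu(b)\mu(b')\,|(b,b')|\,\mathbf 1_{(b,b')\mid h}=Q^{-2i}\sum_{\deg g\leq i}c_g(h)\mu(g)^2m_g(i-\deg g)^2.\]
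Here $m_g(i-\deg g)\lesssim Q$. For nonzero $h\in W$ we also have
\[\sum_{\deg g\leq i}|c_g(h)|\leq\sum_{b\mid h}|b|\,\#\{g:b\mid g,\ \deg g\leq i\}\lesssim Q^i.\]
Thus $\Gamma(h)\lesssim Q^{2-i}$. This suffices, since $14(i-2)\geq k$.

Now let $i>n/2$. For a linear form $\xi$ in $f_0,\ldots,f_{n-1}$, put $\widetilde K(\xi)=\E_{f\in\cM_n}K_i(f)\psi(\xi(f))$. By Parseval's identity, \eqref{monic}, H\"older's inequality and Corollary~\ref{fourth},
\[\sum_{\deg h<n}\Gamma(h)^2=Q^n\sum_\xi|\widetilde K(\xi)|^4\leq Q^{n+3}\sum_{\xi\in V_n^*}|\widehat K_i(\xi)|^4\lesssim Q^6.\]
On squarefree polynomials, $K_i$ depends only on the factorisation type, and the other polynomials form a proportion $1/Q$ of $\cM_n$. The mean of $K_i$ over $\cM_n$ is $Q^{-i}\sum_{b\in\cM_i}\mu(b)=0$. So (D) gives $\Gamma(h)\lesssim Q^{-1/2}$ for $h\neq0$. Hence $\Gamma(h)^{14}\lesssim Q^{-6}\Gamma(h)^2$ for $h\neq0$, and the lemma follows.
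\end{proof}

\begin{corollary}\label{box}
Let $n_0<i\leq n$. For $\mathbf x=(x^{(1)},\ldots,x^{(14)})\in X(\F_Q)^{14}$, put
\[H_Q(\mathbf x)=\E_{y\in W}\prod_{m=1}^{14}K_i(x^{(m)}+y).\]
Then $\E_{\mathbf x\in X^{14}}H_Q(\mathbf x)^2\lesssim Q^{-k}$.
\end{corollary}

\begin{proof}
Expanding the square gives $\E_{y,h\in W}\Gamma_y(h)^{14}$, where
\[\Gamma_y(h)=\E_{x\in X}K_i(x+y)K_i(x+y+h).\]
As a function of $y$, this has mean $\Gamma(h)$. Its other Fourier coefficients are $\E_{f\in\cM_n}K_i(f)K_i(f+h)\psi(\xi(f))$, where $\xi$ is a nonzero linear form in the $f_j$ with $j\in I$. They are $\lesssim Q^{1-n/24}$ by \eqref{monic} and Lemma~\ref{twist}. By Parseval's identity and \eqref{k},
\[\E_{y\in W}\big(\Gamma_y(h)-\Gamma(h)\big)^2\lesssim Q^{k+2-n/12}\leq Q^{-k}.\]
Since $\Gamma_y(h)\lesssim1$, the same bound holds for the $14$th power. Finally, $\E_{h\in W}\Gamma(h)^{14}\lesssim Q^{-k}$ by Lemma~\ref{shifts}.
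\end{proof}

Our last lemma concerns the singular series, and takes place over $\F_q$.

\begin{lemma}\label{sieve}
For $0\leq d\leq n_0$,
\begin{equation}\label{s1}
\sum_{\deg g=d}\mu(g)^2|E(g)|\leq3(q\beta)^{2d}.
\end{equation}
If $0<\rho\leq1$ and $|\widehat\nu_j(r)|\leq\rho$ for all $j$ and all $r\neq0$, then for $1\leq d\leq n_0$,
\begin{equation}\label{s2}
\sum_{\deg g=d,\ g\neq t}\mu(g)^2|E(g)|\leq3(q\beta)^{2d}\rho^{\max(0,\,n/d-6)}.
\end{equation}
\end{lemma}

\begin{proof}
For $1\leq d\leq n_0$, let $\Theta_d$ be the set of reduced fractions $a/g$ with $\deg a<\deg g=d$ and $t\nmid g$. Put
\[A_d=\sum_{\theta\in\Theta_d}\prod_{j=1}^{n-1}|\widehat\nu_j(\theta_j)|.\]
A nonzero proper fraction whose denominator has degree at most $e$ and is coprime to $t$ cannot have $e$ consecutive zero digits. Indeed, the fractional part of its product with any power of $t$ has absolute value at least $q^{-e}$. Applied to differences, this shows that any $2d$ consecutive digits determine $\theta\in\Theta_d$. Also $\sum_r|\widehat\nu_j(r)|^2\leq q\beta$ by Parseval's identity. Applying the Cauchy--Schwarz inequality to the two windows $[1,2d]$ and $[2d+1,4d]$, we get
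\[\sum_{\theta\in\Theta_d}\prod_{j=1}^{4d}|\widehat\nu_j(\theta_j)|\leq(q\beta)^{2d}.\]
Among the digits with $4d<j<n$, at least $\lfloor(n-1-4d)/d\rfloor\geq\max(0,n/d-6)$ are nonzero. Hence $A_d\leq(q\beta)^{2d}\rho^{\max(0,\,n/d-6)}$.

The $g$ of degree $d$ coprime to $t$ contribute at most $A_d$. If $g=tg'$ is squarefree, then $c_g(f)=(q\mathbf 1_{f_0=0}-1)c_{g'}(f)$. The first factor depends only on $f_0$ and has mean absolute value at most $2q\beta$. So for $d\geq2$ these $g$ contribute at most $2q\beta A_{d-1}$. Since $q\beta\geq1$, this proves \eqref{s2}. Taking $\rho=1$ gives \eqref{s1} for $d\geq2$. The cases $d=0,1$ follow from $E(1)=1$, $|E(t)|\leq q\beta$ and $A_1\leq(q\beta)^2$.
\end{proof}

\section{Proof of Theorem~\ref{thm}}

Take $C=(4C_0)^{67200}$ and suppose that $\eta\leq1/C$. Since $\eta\geq q^{-1/2}$, this forces $q\geq C^2$. We shall show that
\begin{equation}\label{goal}
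\E_\nu\Lambda(f)=\fS+O\big(\eta^{n/600}\big).
\end{equation}

First let $n_0<i\leq n$. Write $f=x+y$ with $x\in X$ and $y\in W$. Under $\nu$ the two parts are independent, and $y$ takes each value with probability at most $\beta^k$. By H\"older's inequality, and because even powers of real numbers are non-negative,
\begin{equation}\label{holder}
\begin{split}
\big(\E_\nu K_i(f)\big)^{14}&\leq\E_{y\sim\nu}\big(\E_{x\sim\nu}K_i(x+y)\big)^{14}\\
&\leq(q\beta)^k\,\E_{y\in W}\big(\E_{x\sim\nu}K_i(x+y)\big)^{14}=(q\beta)^k\,\E_{\mathbf x\sim\nu}H_q(\mathbf x).
\end{split}
\end{equation}
In the last expression, the fourteen components of $\mathbf x$ are independent copies of $x$.

Put $m=k+14(n+2i)$. By Lemma~\ref{cubic}, the function $Q^mH_Q$ is a sum $S_Q$ of the kind in Lemma~\ref{transfer}, with $N=14(n-k)$ and $M\leq k+98n$. In particular $N+M\leq112n$. By Corollary~\ref{box}, the hypothesis of that lemma holds with $w=2m-k$. Therefore
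\[\E_{\mathbf x\sim\nu}|H_q(\mathbf x)|\leq(2C_0)^{112n}q^{-k/2}.\]
Inserting this in \eqref{holder} and using \eqref{k}, we find that
\[|\E_\nu K_i(f)|\leq(2C_0)^{8n}\eta^{k/14}\leq(2C_0)^{8n}\eta^{n/560}.\]
Since $\frac1{560}-\frac1{600}=\frac1{8400}$, our choice of $C$ gives
\begin{equation}\label{large}
\sum_{n_0<i\leq n}i\,|\E_\nu K_i(f)|\leq\eta^{n/600}.
\end{equation}

We turn to the terms with $i\leq n_0$. From $\mathbf 1_{b\mid f}=|b|^{-1}\sum_{g\mid b}c_g(f)$ and \eqref{mg} we get
\[-\sum_{i\leq n_0}i\,\E_\nu K_i(f)=\sum_{\deg g\leq n_0}\mu(g)E(g)\lambda_g,\qquad\lambda_g=-\sum_{i=\deg g}^{n_0}iq^{-i}m_g(i-\deg g).\]
Fix $g$ of degree $d\leq n_0$ and write $\prod_{\varpi\mid g}(1-u^{\deg\varpi})^{-1}=\sum_ja_j(qu)^j$, with $a_{-1}=0$. Then
\[m_g(j)=q^j(a_j-a_{j-1}),\qquad\sum_{j\geq0}a_j=\frac{q^d}{\phi(g)},\qquad0\leq a_j\leq\binom{d+j}{d}q^{-j}\leq2^d\Big(\frac2q\Big)^j.\]
Summation by parts gives $\lambda_g=q^{-d}\big(\sum_{j<n_0-d}a_j-n_0a_{n_0-d}\big)$. Hence
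\[\Big|\lambda_g-\frac1{\phi(g)}\Big|=q^{-d}\Big(\sum_{j\geq n_0-d}a_j+n_0a_{n_0-d}\Big)\leq(n_0+2)\Big(\frac2q\Big)^{n_0}.\]
By \eqref{s1}, replacing $\lambda_g$ by $1/\phi(g)$ costs at most $3(n_0+2)^2(2\eta^2)^{n_0}\ll\eta^{n/6}$. Together with \eqref{Ki} and \eqref{large}, this proves \eqref{goal}.

Each polynomial has probability at most $\beta^n$, so the proper prime powers contribute $O(\beta^nq^{n/2})=O(\eta^n)$ to \eqref{goal}. The probability that $f$ is irreducible is therefore
\begin{equation}\label{prob}
\frac1n\Big(\fS+O\big(\eta^{n/600}\big)\Big).
\end{equation}
Finally, $\phi(g)\geq(q/2)^{\deg g}$, so \eqref{s1} gives
\[|\fS-1|\leq3\sum_{d\geq1}(2\eta^2)^d\leq7\eta^2.\]
Taking each $\nu_j$ uniform on $\F_q\setminus\cR$ proves Theorem~\ref{thm}. \qed

\begin{remark}
We have proved \eqref{prob} for all independent coefficients whose laws have atoms at most $1/(C\sqrt q)$. In particular, the forbidden set may change from one position to the next. Since $K_n=\mu$ on $\cM_n$, the bound \eqref{large} also gives $|\E_\nu\mu(f)|\leq\eta^{n/600}$.
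\end{remark}

\section{Proof of Theorem~\ref{thm2}}

By Theorem~\ref{thm}, it is enough to evaluate $\fS$. We have $E(1)=1$ and $E(t)=q\nu_0(0)-1$. So the terms $g=1$ and $g=t$ of \eqref{sing} add up to
\[1-\frac{q\nu_0(0)-1}{q-1}=\frac{q}{q-1}\big(1-\nu_0(0)\big)=\frac{q\kappa}{q-1}.\]
By \eqref{s2} and the inequality $2\eta^2\leq\eta/2$, the remaining terms contribute at most
\[3\sum_{d=1}^{n_0}2^{-d}\eta^d\rho^{\max(0,\,n/d-6)}.\]
The range $d>n/12$ gives $O(\eta^{n/12})$. For $d\leq n/12$ we have $n/d-6\geq n/(2d)$, and the inequality of arithmetic and geometric means gives
\[\eta^d\rho^{n/(2d)}\leq\exp\Big(-\sqrt{2n\log(1/\eta)\log(1/\rho)}\Big).\]
Summing over $d$ completes the proof. \qed

\end{document}
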